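\documentclass[a4paper]{article}

\usepackage{fullpage}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cork}{\mathrm{corank}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{ex}[remark]{Example}

\newcounter{claim}
\newcommand{\Claim}[1]{\refstepcounter{claim}\par\medskip\noindent
  {\sc Claim \theclaim:} {\sl #1}\par\smallskip}
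\newenvironment{cproof}{\noindent{\em Proof:} }
  {\hfill$\Diamond$~{\scriptsize Claim~\theclaim}\par\medskip}

\title{Rank rigidity for\\ random Toeplitz and Hankel matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Toeplitz, Hankel or symmetric Toeplitz matrix with i.i.d.\ non-constant integer entries, for
instance random signs, is invertible with probability tending to $1$. For Toeplitz and Hankel matrices over
$\Fp$ with $p$ odd, we show that every non-constant law gives the same limit distribution of the corank as the
uniform law, with an exponentially small error. Both results follow from a rigidity theorem: under the diagonal
flow, a Laurent series with independent digits converges in law to the Haar measure on the space of lattices.
\end{abstract}

\section{Introduction}

Let $\xi$ be a non-constant random variable. A large square matrix filled with independent copies of $\xi$ is
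invertible with probability close to $1$. This was proved by J.~Koml\'os \cite{Komlos}, and by K.~Costello,
T.~Tao and V.~Vu \cite{CTV} for symmetric Bernoulli matrices. Over a prime field, the probability that a matrix
with i.i.d.\ entries is singular has a limit which does not depend on the law of $\xi$ \cite{CRR,KK}. These
results use the new random variables brought by each row. The Hankel, Toeplitz and symmetric Toeplitz matrices
$$H_n(\xi)=(\xi_{i+j-1})_{1\leq i,j\leq n},\qquad T_n(\xi)=(\xi_{n+i-j})_{1\leq i,j\leq n},\qquad
S_n(\xi)=(\xi_{|i-j|})_{1\leq i,j\leq n}$$
contain fewer than $2n$ variables in all. Their spectra have been much studied since \cite{BDJ}, and the
invertibility of circulant matrices can be handled by diagonalizing them \cite{Meckes}. However, to our
knowledge it has remained open whether $H_n$, $T_n$ and $S_n$ are invertible with high probability when the
$\xi_i$ are random signs. We answer this question here. Reversing the columns of $H_n$ gives $T_n$, so these two
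models have the same rank.

The question is close to the ergodic theory of cellular automata (CA). The determinants
$D_n^i=\det(\xi_{i+j+l})_{0\leq j,l<n}$ satisfy the local rule
$D_{n+1}^{i}D_{n-1}^{i+2}=D_n^{i}D_n^{i+2}-(D_n^{i+1})^2$, and the array they form is known as the number wall
\cite{Lunnon}. So we are asking whether a nonlinear local rule forgets the law of its initial configuration.
Linear CA do forget it in Ces\`aro mean, by results of D.~Lind \cite{Lind} and of M.~Pivato and R.~Yassawi
\cite{PY}, although those with scalar coefficients never do so along all times \cite{HST}.

We need some notation in order to state the results. Throughout the paper $p$ is an odd prime. Let
$K=\Fp((t^{-1}))$ and $\pi=t^{-1}$. If $x=\sum_ix_i\pi^i\in K$, we call $x_i$ the {\em digit} of index $i$. We
write $v(x)$ for the smallest index of a nonzero digit, $|x|=p^{-v(x)}$ and $\Oo=\Fp[[\pi]]$. The norm of a
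vector or a matrix is the largest absolute value of its entries. Put
$$G=\SL_2(K),\qquad\Gamma=\SL_2(\Fp[t]),\qquad a=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$
The quotient $X=G/\Gamma$ is the space of {\em lattices} $g\,\Fp[t]^2$ with $g\in G$. It carries a unique
$G$-invariant probability measure, the {\em Haar measure} $\lambda_X$. Let $G_0=\SL_2(\Oo)$ and, for $r\geq1$,
let $G_r$ be the normal subgroup of $G_0$ formed by the matrices congruent to the identity modulo $\pi^r$.

Fix $0<\delta<1$. A random sequence $c=(c_i)_{i\geq1}$ in $\Fp$ is {\em $\delta$-admissible} if
$$c_i=b_{i,0}+\sum_{j=1}^ib_{i,j}\,\xi_j,$$
where the $b_{i,j}\in\Fp$ are deterministic, $b_{i,i}\neq0$, and the $\xi_j$ are independent and take no value
with probability larger than $1-\delta$. The main example is $c_i=\xi_i$; the general form is needed for $S_n$.
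We associate to $c$ the series $\Theta=\sum_{i\geq1}c_i\pi^i$. Finally, let
$$m_p(0)=1-\frac1p\qquad\text{and}\qquad m_p(h)=\frac{p^2-1}{p^{2h+1}}\quad\text{for }h\geq1.$$

For uniform entries the rank is known through an exact enumeration, see also \cite{KL}:

\begin{theorem}[\cite{Daykin}]\label{Day}
If the $\xi_i$ are independent and uniform in $\Fp$, then $\Pb(\cork\,H_n(\xi)=h)=m_p(h)$ for $0\leq h<n$.
\end{theorem}

To leave the uniform case we use entropy in place of enumeration. Entropy also appears in a theorem of M.~Sablik, which
extends work of B.~Host, A.~Maass and S.~Mart\'{\i}nez \cite{HMM}. We quote it for the alphabet $\Fp$ and denote
the shift by $\sigma$.

\begin{theorem}[\cite{Sablik}]\label{Sab}
Let $F$ be a linear CA on $\Fp^{\Z}$ with at least two nonzero coefficients, and let $p_1$ be the least common
period of the points of its kernel. Let $\mu$ be an $(F,\sigma)$-invariant probability measure such that:
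\begin{enumerate}
\item $\mu$ is ergodic for the joint action;
\item $\sigma$ and $\sigma^{pp_1}$ have the same invariant sets modulo $\mu$;
\item $h_\mu(F)>0$.
\end{enumerate}
Then $\mu$ is the Haar measure.
\end{theorem}

The idea of that proof is to condition $\mu$ on the fibres of $F^n$, which are cosets of finite groups. An
entropy formula shows that the conditional measures are nontrivial. The shift permutes each of these finite
groups and leaves the conditional measures unchanged. This produces so many symmetries that every nontrivial
character has integral zero. Our proof also involves fibres and an entropy formula, at a finite resolution, for the maps $x\mapsto
a^mu(\theta)x$ on $X$. Here is our main result:

\vspace{6pt}\noindent{\bf Theorem \ref{main}.} {\em For every $r_0\geq0$ there are $C,\kappa>0$, depending only
on $p$, $\delta$ and $r_0$, such that for every $\delta$-admissible sequence, every bounded $G_{r_0}$-invariant
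function $f:X\to\R$ and every $n\geq1$,
$$\Big|\E f\big(a^nu(\Theta)\Gamma\big)-\int_Xf\,d\lambda_X\Big|\leq Ce^{-\kappa n}\|f\|_\infty.$$}

\noindent The corank of $H_n(c)$ is a $G_0$-invariant function of the lattice $a^nu(\Theta)\Gamma$. So
Theorem~\ref{Day} holds, up to an exponentially small error, for all non-constant laws:

\vspace{6pt}\noindent{\bf Corollary \ref{rank}.} {\em There are $C,\kappa>0$, depending only on $p$ and
$\delta$, such that for every $\delta$-admissible sequence, every $h\geq0$ and every $n\geq1$,
$$\big|\Pb(\cork\,H_n(c)=h)-m_p(h)\big|\leq Ce^{-\kappa n}.$$}

\noindent Reducing modulo large primes, we obtain the answer to the initial question:

\vspace{6pt}\noindent{\bf Theorem \ref{zero}.} {\em Let $(\xi_i)_{i\geq0}$ be independent copies of a
non-constant complex random variable whose atoms lie in a finitely generated subring of $\C$; for instance it is
integer valued, or has finitely many atoms. Then each of the matrices $H_n(\xi)$, $T_n(\xi)$ and $S_n(\xi)$ is
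invertible with probability tending to $1$.}

\vspace{6pt}
The closest earlier work concerns the real numbers. For self-similar measures on $\R$, D.~Simmons and B.~Weiss
\cite{SW} proved equidistribution in $\SL_2(\R)/\SL_2(\Z)$ on average over time, and T.~B\'enard, W.~He and
H.~Zhang \cite{BHZ} proved it at all times, with a rate. We take from \cite{BHZ} the division of the proof into
three steps: obtain positive dimension, increase it, and conclude by mixing. This scheme goes back to
\cite{BFLM}. Our entropy formula is an ultrametric version of the subcritical multislicing estimate of
\cite{BH}. In those papers the increase of dimension comes from J.~Bourgain's projection theorem
\cite{Bourgain}, which is false over $K$ because of subfields such as $\Fp((t^{-2}))$. We keep Bourgain's
reduction of a projection to a product set, and we replace the sum-product theorem by a computation with
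characters, Lemma~\ref{energy}. That lemma uses the randomness of every digit, as in \cite{Lind,PY}, through a
high moment of the Fourier transform, as in the flattening estimates of \cite{Khalil}.

Section~2 translates the rank into the language of lattices and establishes the entropy formula. Section~3
contains the proofs of Theorem~\ref{main} and Corollary~\ref{rank}. In Section~4 we show by examples why the
hypotheses are needed, and we list what our method leaves open. Section~5 treats symmetric Toeplitz matrices and
characteristic zero.

\section{Entropy formulas for random lattices}

We use four standard properties of $X$. The first one is the description of the quotient of the Bruhat--Tits
tree by $\Gamma$ \cite[II.1.6]{Serre}, and the next two follow from it by direct computation.
\begin{itemize}
\item[(A)] Every $x\in X$ belongs to $G_0a^h\Gamma$ for a unique integer $h=h(x)\geq0$, its {\em height}. The
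$\Fp$-space $x\cap\pi\Oo^2$ has dimension $h$, and the shortest nonzero vectors of $x$ have norm $p^{-h}$.

\item[(B)] The stabilizer of $a^h\Gamma$ in $G_0$ is $\SL_2(\Fp)$ if $h=0$. Otherwise it consists of the lower
triangular matrices with diagonal entries in $\Fp^*$ whose lower entry is a polynomial in $\pi$ of degree at
most $2h$. Hence the stabilizer of $x$ in $G_0$ has at most $p^{2h(x)+3}$ elements, and $G_r$ acts freely on
$X_r=\{x:h(x)<r/2\}$.

\item[(C)] The measure of a $G_0$-orbit is $(p-1)(p^2-1)$ divided by the order of the stabilizer. Hence
$\lambda_X\{x:h(x)=h\}=m_p(h)$, and $\lambda_X(G_rx)\geq p^{-3r}$ for $x\in X_r$.

\item[(D)] (Exponential mixing, see \cite{AGP,BL}.) For every $r\geq0$ there are $C,\tau>0$ such that, for every
bounded $G_r$-invariant function $f$ of integral zero and every $g\in G$,
$$\Big|\int_Xf(gx)f(x)\,d\lambda_X(x)\Big|\leq C\|g\|^{-\tau}\|f\|_\infty^2.$$
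\end{itemize}

\begin{remark}
The statements on matrices only use (D) with $r=0$, and this case is elementary. Let $\|g\|=p^l$. The average of
$f(gkx)$ over $k\in G_0$ is the mean of $f$ at the end of a uniform non-backtracking path of length $2l$ in the
tree. The quotient of the tree is a ray, in which height $h$ corresponds to the vertex $2h$. A vertex above
$i\geq1$ has one neighbour above $i+1$ and $p$ neighbours above $i-1$. So the projected path climbs for a
geometric time, descends to $0$, and then makes independent excursions, of length $2d$ with probability
$(p-1)p^{-d}$. From then on it is at $0$ at each even time with probability $1-1/p$, independently of its
earlier visits. Two independent paths started from $\lambda_X$ therefore meet at $0$ after a time with an
exponential tail. Coupling them from that time on gives (D).
\end{remark}

\begin{lemma}\label{dict}
For every sequence $c$, one has $\cork\,H_n(c)=h(a^nu(\Theta)\Gamma)$.
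\end{lemma}
\begin{proof}
The vectors of this lattice are $(t^n(P+Q\Theta),t^{-n}Q)$ with $P,Q\in\Fp[t]$. Such a vector lies in $\pi\Oo^2$
iff $\deg Q<n$ and $v(P+Q\Theta)>n$. Write $Q=\sum_{j=1}^nq_jt^{j-1}$. For $i\geq1$, the digit of index $i$ of
$Q\Theta$ is $\sum_jc_{i+j-1}q_j$. So the condition says that $(q_j)$ is in the kernel of $H_n(c)$ and that $-P$
is the polynomial part of $Q\Theta$. We conclude by (A).
\end{proof}

Say that a random element $z$ of $K$ is {\em spread} on an interval $J\subset\Z$ if the following holds for
every $i\in J$: given the digits of index smaller than $i$, the digit of index $i$ takes no value with
probability larger than $1-\delta$. Suppose that a map $\phi$ satisfies $v(\phi(x)-\phi(y))=v(x-y)+b$ on the set
of values of $z$. Then the digits of $z$ below $i$ and those of $\phi(z)$ below $i+b$ determine each other, so
\begin{equation}\label{simil}
z\text{ is spread on }J\quad\Longrightarrow\quad\phi(z)\text{ is spread on }J+b.
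\end{equation}

From now on $c$ is $\delta$-admissible. We can write $\Theta=e_0+\sum_{j\geq1}\xi_je_j$, where the $e_j$ are
deterministic, $e_0\in\pi\Oo$ and $v(e_j)=j$ for $j\geq1$. In particular $\Theta$ is spread on $[1,\infty)$.
Define
$$\Theta_n=e_0+\sum_{j=1}^{2n}\xi_je_j,\qquad Y_n=a^nu(\Theta_n)\Gamma,$$
and let $\nu_n$ be the law of $Y_n$. Since $a^nu(x)a^{-n}=u(t^{2n}x)$, we have
\begin{equation}\label{walk}
Y_{n+m}=a^mu(\theta)Y_n,\qquad\text{where }\theta=t^{2n}(\Theta_{n+m}-\Theta_n).
\end{equation}
The variable $\theta$ belongs to $\pi\Oo$, is independent of $Y_n$, and is spread on $[1,2m]$. In the same way,
\begin{equation}\label{tail}
a^nu(\Theta)\Gamma=u(\theta_\infty)Y_n,\qquad\text{with }\theta_\infty\in\pi\Oo\text{ independent of }Y_n.
\end{equation}
We will also use that $a^{m}G_ra^{-m}$ and $a^{-m}G_ra^{m}$ are contained in $G_{r-2m}$ when $r\geq2m$.

\begin{lemma}\label{height}
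For all $n\geq0$ and all integers $H\geq1$, one has $\Pb(h(Y_n)\geq H)\leq\delta^{-1}(1-\delta)^H$.
\end{lemma}
\begin{proof}
By \eqref{tail}, $Y_n$ has the same height as $a^nu(\Theta)\Gamma$. If this height is at least $H$, then by (A)
there is $(P,Q)\neq(0,0)$ with $\deg Q\leq n-H$ and $v(P+Q\Theta)\geq n+H$. Necessarily $Q\neq0$. With
$d=\deg Q$ we get $v(\Theta+P/Q)>n+d$, and $n+d>2d$. The difference of two distinct fractions whose denominators
have degree $d$ has valuation at most $2d$. So, for a given $d$, the first $2d$ digits of $\Theta$ determine
$P/Q$, and hence they prescribe the next $n-d$ digits. This has probability at most $(1-\delta)^{n-d}$. It
remains to sum over $d\leq n-H$.
\end{proof}

We measure entropy through information functions. Let $Y$ be a random lattice with finitely many values and with
law $\nu$. For a compact open subgroup $L$ of $G$, put
$$I(L)=-\log_p\nu(LY).$$
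The mean of this random variable is the entropy of the partition of $X$ into $L$-orbits. The usual inequalities
between entropies hold for these variables outside events of small probability:

\begin{lemma}\label{info}
Let $w>0$, and let $L,L'\subset L''\subset G_s$ be compact open subgroups. Each of the following events has
probability at most $p^{-w}$:
\begin{itemize}
\item[(a)] $Y\in X_s$ and $I(L)+I(L')<I(L\cap L')+I(L'')-w$;
\item[(b)] $I(L)>I(L'')+\log_p[L'':L]+w$;
\item[(c)] $\mathsf p(Z)>p^w\,\mathsf p(Z|U)$, where $Z$ and $U$ are any discrete random variables,
$\mathsf p(z)=\Pb(Z=z)$ and $\mathsf p(z|y)=\Pb(Z=z\,|\,U=y)$.
\end{itemize}
\end{lemma}
\begin{proof}
By Markov's inequality it is enough to check that
$$\E\Big[\mathbf 1_{X_s}(Y)\frac{\nu(LY)\,\nu(L'Y)}{\nu((L\cap L')Y)\,\nu(L''Y)}\Big]\leq1,\qquad
\E\Big[\frac{\nu(L''Y)}{\nu(LY)}\Big]\leq[L'':L],\qquad\E\Big[\frac{\mathsf p(Z)}{\mathsf p(Z|U)}\Big]\leq1.$$
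The last two follow by writing out the sums. The first expectation is the sum of $\nu(LO)\nu(L'O)/\nu(L''O)$
over the $(L\cap L')$-orbits $O\subset X_s$ of positive measure. As $G_s$ acts freely on $X_s$, the pair
$(LO,L'O)$ determines $O$. So the terms coming from one $L''$-orbit $O''$ add up to at most $\nu(O'')$.
\end{proof}

We now describe the fibres of the map $x\mapsto a^mu(\theta)x$ when its image is observed modulo $G_{2s}$, where
$s=2m$. They are the orbits of the group
$$N_\theta=u(-\theta)\,N\,u(\theta),\qquad\text{where}\quad N=a^{-m}G_{2s}a^m=G\cap
\begin{pmatrix}1+\pi^{2s}\Oo&\pi^{3s}\Oo\\\pi^s\Oo&1+\pi^{2s}\Oo\end{pmatrix}.$$
For $\theta\in\Oo$ we have $G_{3s}\subset N_\theta\subset G_s$. Let $R=\Oo/\pi^s\Oo$, and let $\Q$ be the
$R$-module of polynomials in $T$ of degree at most $2$. Since $p$ is odd, for $l=1,2$ the map
$$1+\pi^{ls}\begin{pmatrix}y&x\\z&*\end{pmatrix}\longmapsto q(T)=x-2yT-zT^2$$
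is a group isomorphism from $G_{ls}/G_{(l+1)s}$ onto $\Q$. It turns the conjugation $g\mapsto
u(\theta)gu(-\theta)$ into the substitution $q(T)\mapsto q(T+\theta)$. Therefore, for $1\leq j\leq s$,
\begin{equation}\label{layers}
N_\theta G_{2s}/G_{2s}=R\,(T-\theta)^2,\qquad(N_\theta\cap G_{2s})G_{2s+j}/G_{3s}=\{q\in\Q:q(\theta)\equiv0
\bmod\pi^j\}.
\end{equation}

Fix a small $\eta>0$, let $s=2m$ be large, and put $D=\lceil\eta s\rceil$. An event is {\em negligible} if its
probability is at most $Cp^{-\kappa s}$, where $C,\kappa>0$ depend only on $p$, $\delta$ and $\eta$ (and, in
Section~3, on a parameter $\beta$). We write $U\lesssim U'$ if $U\leq U'+C_0\eta s$ outside a negligible event,
where $C_0$ is an absolute constant. We write $U\approx U'$ if $U\lesssim U'$ and $U'\lesssim U$. The constants
implied by $O(\eta s)$ are also absolute.

Take $Y=Y_n$. Let $\theta_0,\theta_1,\theta_2,\theta_3$ be independent copies of the variable $\theta$ of
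\eqref{walk}, independent of $Y$. By Lemma~\ref{height}, and because $\theta$ is spread, outside a negligible
event we have
\begin{equation}\label{sep}
Y\in X_s\qquad\text{and}\qquad1\leq v(\theta_i-\theta_l)\leq D\quad\text{for all }i\neq l.
\end{equation}
Write $N_i=N_{\theta_i}$ and $I_r=I(G_r)$, and define
$$P_i=I(N_iG_{2s})-I_s,\qquad L_i^j=I\big((N_i\cap G_{2s})G_{2s+j}\big)-I_{2s},\qquad L_i=L_i^s=I(N_i\cap
G_{2s})-I_{2s}.$$

\begin{prop}\label{formula}
Let $1\leq j\leq s$, and let the sums below run over any three of the four indices. Then:
\begin{itemize}
\item[(a)] $I(N_i)\gtrsim I_s+P_i+L_i$ for each $i$;
\item[(b)] $\sum P_i\gtrsim2(I_{2s}-I_s)$;
\item[(c)] $\sum L_i^j\gtrsim I_{2s+j}-I_{2s}$.
\end{itemize}
In particular $\sum I(N_i)\gtrsim I_s+I_{2s}+I_{3s}$.
\end{prop}
\begin{proof}
We condition on the $\theta_i$, assume \eqref{sep}, and use Lemma~\ref{info} with $w=\eta s$. By symmetry we can
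take the indices $1,2,3$. Part (a) is Lemma~\ref{info}(a) for the groups $N_i$, $G_{2s}$ and $N_iG_{2s}$. For
the other two parts, recall that a square matrix over $\Oo$ whose determinant has valuation $d$ has a kernel of
size at most $p^d$ modulo any power of $\pi$. This follows from the Smith normal form.

Proof of (b): Let $M_i=N_iG_{2s}$. The product $M_1M_2$ is a group because $G_s/G_{2s}$ is Abelian. We have
$$I(M_1)+I(M_2)\gtrsim I(M_1\cap M_2)+I(M_1M_2),\qquad I(M_1M_2)+I(M_3)\gtrsim I(M_1M_2\cap M_3)+I_s.$$
The determinant of the three polynomials $(T-\theta_i)^2$ is $\pm2\prod_{i<l}(\theta_i-\theta_l)$, which has
valuation at most $3D$. So, by \eqref{layers}, $G_{2s}$ has index at most $p^{3D}$ in $M_1\cap M_2$ and in
$M_1M_2\cap M_3$. By Lemma~\ref{info}(b), the information of each of these two groups is $\gtrsim I_{2s}$.
Adding the two inequalities gives $\sum I(M_i)\gtrsim2I_{2s}+I_s$, which is (b).

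Proof of (c): Now let $M_i=(N_i\cap G_{2s})G_{2s+j}$. Two applications of Lemma~\ref{info}(a) with $L''=G_{2s}$
give $\sum I(M_i)\gtrsim I(M_1\cap M_2\cap M_3)+2I_{2s}$. By \eqref{layers} and the Vandermonde determinant,
$G_{2s+j}$ has index at most $p^{3D}$ in $M_1\cap M_2\cap M_3$. We conclude by Lemma~\ref{info}(b).
\end{proof}

By this formula, if $I_r$ is at least proportional to $r$ at time $n$, then the same bound holds at the scale
$2s$ at time $n+m$, up to a small loss. In the next section we show that there is in fact a gain, as long as the
entropy is not maximal.

\section{Proof of main theorems}

We begin with the computation on characters. Given $0<\eps<1$, let $k=k(\eps)$ be the smallest positive integer
such that
$$1+p\,\vartheta^{k}\leq p^{\eps},\qquad\text{where }\vartheta=1-\delta\big(1-\cos(2\boldsymbol\pi/p)\big)
\text{ and }\boldsymbol\pi=3.14\ldots$$
Note that $0\leq\vartheta<1$, since $\delta\leq1-1/p$ for any admissible sequence.

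\begin{lemma}\label{energy}
Let $A,B\subset R$, let $e,j\geq0$ be integers with $j\leq s$, and let $\zeta$ be a random element of $\Oo$
which is spread on $[e,s-1]$. Denote by $\En(\zeta)$ the number of $(x,x',y,y')\in A^2\times B^2$ such that
$x+\zeta y=x'+\zeta y'$. Then
$$\E\,\En(\zeta)\leq|A|\cdot\#\{(y,y')\in B^2:y\equiv y'\bmod\pi^j\}+|A|\,|B|^2\Big(|A|\,p^{\,e+j-(1-\eps)s}
\Big)^{1/2k}.$$
\end{lemma}
\begin{proof}
Each pair $(y,y')$ contributes at most $|A|$ quadruples, which accounts for the first term. Now fix a pair with
$y\not\equiv y'$ modulo $\pi^j$. Lift $y'-y$ to an element $d\in\Oo$ and put $z=\zeta d$. By \eqref{simil}, $z$
is spread on $[e+j,s-1]$.

Suppose that $\omega\in\Fp$ takes no value with probability larger than $1-\delta$. Two independent copies of
$\omega$ differ with probability at least $\delta$, so $|\E\psi(\omega)|^2\leq\vartheta$ for every nontrivial
character $\psi$ of $\Fp$. By Fourier inversion, a signed sum of $2k$ independent variables of this kind takes
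each value with probability at most $1/p+\vartheta^k\leq p^{-(1-\eps)}$.

Let $z_1,\dots,z_{2k}$ be independent copies of $z$. Addition in $K$ has no carries, so we can apply the last
bound to each digit of index in $[e+j,s-1]$ in turn, conditioning on the earlier digits of all the $z_i$.
Summing over the characters $\chi$ of the additive group $R$, we obtain
$$\sum_\chi|\E\chi(z)|^{2k}=p^s\,\Pb\big(z_1+\dots+z_k\equiv z_{k+1}+\dots+z_{2k}\bmod\pi^s\big)\leq
p^{\,e+j+\eps s}.$$

Put $W(\chi)=p^{-s}|\sum_{x\in A}\chi(x)|^2$. Then $\sum_\chi W(\chi)=|A|$ and $W(\chi)\leq p^{-s}|A|^2$. The
number of $(x,x')\in A^2$ with $x-x'=z$ in $R$ is $\sum_\chi W(\chi)\chi(z)$. By H\"older's inequality its mean
is at most
$$|A|^{1-1/2k}\Big(\sum_\chi W(\chi)\,|\E\chi(z)|^{2k}\Big)^{1/2k}\leq|A|\Big(|A|\,p^{\,e+j-(1-\eps)s}
\Big)^{1/2k}.$$
Summing over the pairs $(y,y')$ gives the second term.
\end{proof}

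We can now prove the theorem announced in the introduction.

\begin{theorem}\label{main}
For every $r_0\geq0$ there are $C,\kappa>0$, depending only on $p$, $\delta$ and $r_0$, such that for every
$\delta$-admissible sequence, every bounded $G_{r_0}$-invariant function $f:X\to\R$ and every $n\geq1$,
$$\Big|\E f\big(a^nu(\Theta)\Gamma\big)-\int_Xf\,d\lambda_X\Big|\leq Ce^{-\kappa n}\|f\|_\infty.$$
\end{theorem}
\begin{proof}
For $0<\beta<1$, consider the following property:
\begin{itemize}
\item[$(\mathrm E_\beta)$] There are $C,\kappa>0$, depending only on $p$, $\delta$ and $\beta$, such that for
all $r\geq1$ and $n\geq Cr$,
$$\Pb\big(\nu_n(G_rY_n)>p^{-3\beta r}\big)\leq Cp^{-\kappa r}.$$
\end{itemize}
It is enough to verify this for large $r$, and it remains true when $\beta$ is decreased. We first prove it for
some $\beta>0$ and then for all $\beta<1$. Put $\delta'=-\log_p(1-\delta)\in(0,1]$.

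\Claim{Property $(\mathrm E_\beta)$ holds for $\beta=\delta'/30$.}
\begin{cproof}
Let $m=\lfloor(r-1)/4\rfloor$ and $n\geq m$. Write $Y_n=a^mu(\theta)y$ with $y=Y_{n-m}$, and condition on $y$.
Suppose that two values $\theta$ and $\theta'$ lead to the same $G_r$-orbit. Since $a^{-m}G_ra^m\subset
G_{r-2m}$ and $G_{r-2m}$ is normal in $G_0$, we get $u(\theta'-\theta)y\in G_{r-2m}\,y$. So $u(\theta'-\theta)$
is congruent modulo $\pi^{r-2m}$ to an element of the stabilizer of $y$ in $G_0$. By (B), the values leading to
a given orbit fall into at most $p^{2h(y)+3}$ classes modulo $\pi^{r-2m}$. As $r-2m>2m$, each class has
probability at most $p^{-2\delta'm}$.

By Lemma~\ref{height}, $h(y)\leq\delta'm/2$ outside an event of probability exponentially small in $r$. In that
case every $G_r$-orbit has conditional probability at most $p^{3-\delta'm}$. Lemma~\ref{info}(c), with $Z=G_rY_n$
and $U=y$, then shows that $\nu_n(G_rY_n)\leq p^{-\delta'm/2}$ outside another event of exponentially small
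probability. Finally, $\delta'm/2\geq\delta'r/10$ for large $r$.
\end{cproof}

Assume now that $(\mathrm E_\beta)$ holds for some $0<\beta<1$. Put
$$\eps=\frac{1-\beta}4,\qquad k=k(\eps),\qquad\gamma=\min\Big(\beta\eps,\frac\eps k\Big),\qquad j=\lfloor\eps
s\rfloor,$$
and let $\eta$ be a sufficiently small absolute constant times $\gamma$. We use the notation of
Proposition~\ref{formula}, with $s=2m$ large and $n\geq3Cs$. Outside a negligible event, $(\mathrm E_\beta)$
gives
\begin{equation}\label{lower}
I_r\geq3\beta r\qquad\text{for }r\in\{s,\ 2s,\ 2s+j,\ 3s\}.
\end{equation}
Let $\Bad$ be the event that no entropy is gained in any of the four directions:
$$\Bad=\{I(N_i)\leq(6\beta+\eta)s\ \text{ for }i=0,1,2,3\}.$$

\Claim{On $\Bad$ one has $I_{3s}-I_{2s}\approx3\beta s$, $\ L_i\approx\beta s$ for each $i$, and
$\max(L_1^j,L_2^j,L_3^j)\gtrsim\beta j$.}
\begin{cproof}
On $\Bad$, Proposition~\ref{formula} gives $I_s+I_{2s}+I_{3s}\lesssim18\beta s$. Together with \eqref{lower},
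this forces $I_{ls}\approx3\beta ls$ for $l=1,2,3$. For any three indices, parts (a) and (b) of the proposition
give $\sum L_i\lesssim18\beta s-I_s-2I_{2s}\approx3\beta s$, and part (c) gives $\sum L_i\gtrsim3\beta s$. So
the four sums of three terms are all $\approx3\beta s$. Solving this linear system, we find $L_i\approx\beta s$
for each $i$. Finally, part (c) and \eqref{lower} give $L_1^j+L_2^j+L_3^j\gtrsim I_{2s+j}-I_{2s}\gtrsim3\beta j$.
\end{cproof}

\Claim{The event $\Bad$ is negligible.}
\begin{cproof}
Let $\eta'=C_1\eta$, where $C_1$ is an absolute constant large enough for Claim~2. Let $\Bad'$ be the event that
\eqref{sep} holds and
$$I_{3s}-I_{2s}\geq(3\beta-\eta')s,\qquad L_i\leq(\beta+\eta')s\quad(0\leq i\leq3),\qquad L_2^j\geq\beta
j-\eta's.$$
The variables $\theta_1,\theta_2,\theta_3$ are exchangeable. So, by Claim~2, it suffices to show that $\Bad'$ is
negligible.

We condition on the orbit $G_{2s}Y$, on $\theta_1,\theta_2,\theta_3$, and on the digits of $\theta_0$ of index
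at most $D$. These data decide whether \eqref{sep} holds, and we assume that it does. Choose a point $y$ of the
orbit. Then $Y=gy$ for a unique $g\in G_{2s}$; let $V\in\Q$ be the class of $g$ modulo $G_{3s}$. Let $\rho$ be
the conditional law of $V$. The variables $V$ and $\theta_0$ are conditionally independent. By \eqref{layers},
$$p^{-(I_{3s}-I_{2s})}=\rho(\{V\}),\qquad p^{-L_i^l}=\rho\{q:q(\theta_i)\equiv V(\theta_i)\bmod\pi^l\}\quad(1\leq
l\leq s).$$

Put $M=p^{(\beta+\eta')s}$ and $A_i=\{x\in R:\rho\{q:q(\theta_i)=x\}\geq1/M\}$, so that $|A_i|\leq M$. Let $B$
be the set of $x\in A_2$ such that $\rho\{q:q(\theta_2)\equiv x\bmod\pi^j\}\leq p^{-\beta j+\eta's}$. Each class
modulo $\pi^j$ contains at most $Mp^{-\beta j+\eta's}$ points of $B$. The sets $A_1$, $B$ and $A_3$ are
determined by the conditioning. On $\Bad'$ we have
\begin{equation}\label{grid}
\rho(\{V\})\leq p^{-(3\beta-\eta')s}\qquad\text{and}\qquad\big(V(\theta_0),V(\theta_1),V(\theta_2),V(\theta_3)
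\big)\in A_0\times A_1\times B\times A_3.
\end{equation}

These four values are linearly related. For a polynomial $q$ of degree at most $2$ over $\Oo$, Lagrange's
formula reads
$$q(\theta_0)=\sum_{i=1}^3\ell_i\,q(\theta_i),\qquad\ell_i=\prod_{l\in\{1,2,3\}\setminus\{i\}}
\frac{\theta_0-\theta_l}{\theta_i-\theta_l},$$
and $|v(\ell_i)|\leq2D$ by \eqref{sep}. After multiplication by $\pi^{4D}/\ell_1$ all the coefficients belong to
$\Oo$. So for every $q\in\Q$ we have, in $R$,
\begin{equation}\label{lagrange}
\pi^{4D}q(\theta_1)+\zeta\,q(\theta_2)=\zeta_0\,q(\theta_0)-\zeta_3\,q(\theta_3),\qquad\text{with}\quad
\zeta=-\pi^{4D}\,\frac{\theta_1-\theta_3}{\theta_2-\theta_3}\cdot\frac{\theta_0-\theta_1}{\theta_0-\theta_2},
\end{equation}
where $\zeta_0,\zeta_3\in\Oo$ depend only on the $\theta_i$.

Consider $\zeta$ as a function of $\theta_0$. For two values $\theta_0,\theta_0'$ compatible with the
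conditioning,
$$\zeta(\theta_0)-\zeta(\theta_0')=-\pi^{4D}\,\frac{(\theta_1-\theta_3)(\theta_1-\theta_2)}
{(\theta_2-\theta_3)(\theta_0-\theta_2)(\theta_0'-\theta_2)}\,(\theta_0-\theta_0').$$
The valuation of the factor in front of $\theta_0-\theta_0'$ is a constant $b\in[0,6D]$. Under the conditioning,
$\theta_0$ is spread on $[D+1,s]$. So, by \eqref{simil}, $\zeta$ is spread on $[7D+1,s]$. We apply
Lemma~\ref{energy} to the sets $A=\pi^{4D}A_1$ and $B$, with $e=7D+1$. Since $\beta+2\eps-1=-2\eps$, it gives
\begin{equation}\label{gain}
\E\,\En(\zeta)\leq M^3\Big(p^{-\beta\eps s+O(\eta s)}+p^{-\eps s/k+O(\eta s)}\Big)\leq M^3p^{-\gamma s+O(\eta
s)}.
\end{equation}

Now fix $\theta_0$ and count the polynomials $V$ which satisfy the second condition of \eqref{grid}. The map
$q\mapsto(q(\theta_1),q(\theta_2),q(\theta_3))$ is at most $p^{3D}$-to-one, and multiplication by $\pi^{4D}$ is
at most $p^{4D}$-to-one. There are at most $M$ choices for $V(\theta_3)$. For each of them, \eqref{lagrange}
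says that the pair $(x,x_2)=(\pi^{4D}V(\theta_1),V(\theta_2))\in A\times B$ has $x+\zeta x_2$ in a given set of
size at most $|A_0|\leq M$. By the Cauchy--Schwarz inequality there are at most $(M\,\En(\zeta))^{1/2}$ such
pairs. We multiply by the bound on $\rho(\{V\})$ and average over $\theta_0$, using \eqref{gain} and Jensen's
inequality. The conditional probability of $\Bad'$ is then at most
$$p^{-(3\beta-\eta')s}\,p^{7D}\,M^{3/2}\,\big(\E\,\En(\zeta)\big)^{1/2}\leq p^{-\gamma s/2+O(\eta s)}.$$
By the choice of $\eta$, this is at most $p^{-\gamma s/4}$.
\end{cproof}

\Claim{Property $(\mathrm E_\beta)$ holds for every $\beta<1$.}
\begin{cproof}
Given $Y$, the four events which define $\Bad$ are independent and have the same probability. By Jensen's
inequality, $\Pb(I(N_0)\leq(6\beta+\eta)s)\leq\Pb(\Bad)^{1/4}$. So this event is negligible, by Claim~3. By
\eqref{walk} and the definition of $N_\theta$, the conditional probability of the orbit $G_{2s}Y_{n+m}$ given
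$\theta$ is $\nu_n(N_\theta Y_n)$, which has the same law as $p^{-I(N_0)}$. Lemma~\ref{info}(c), with
$w=\eta s/2$, shows that outside a negligible event
$$\nu_{n+m}(G_{2s}Y_{n+m})\leq p^{-(6\beta+\eta/2)s}.$$
Given a large $r$, take for $s$ the largest even integer with $2s\leq r$. Then $G_r\subset G_{2s}$ and
$(6\beta+\eta/2)s\geq3(\beta+\eta/13)r$. Thus $(\mathrm E_\beta)$ implies $(\mathrm E_{\beta+\eta/13})$. The
number $\eta$ is bounded below when $\beta$ stays in a compact subset of $(0,1)$. Starting from Claim~1, we
therefore pass any given $\beta<1$ in finitely many steps.
\end{cproof}

It remains to convert almost maximal entropy into convergence. For $z\in\Oo$, the function $x\mapsto f(u(z)x)$
is $G_{r_0}$-invariant and has the same integral and the same norm as $f$. So, by \eqref{tail}, it suffices to
estimate $\E f(Y_{n+m})$ for a suitable choice of $n$ and $m$ with a given sum. We may assume that $f$ has
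integral zero and that $\|f\|_\infty\leq1$. With $\theta$ as in \eqref{walk}, put
$$\Phi(x)=\E f(a^mu(\theta)x),\qquad r=r_0+2m.$$
Then $\E f(Y_{n+m})=\E\Phi(Y_n)$, and $\Phi$ is $G_r$-invariant. Let $\theta'$ be an independent copy of
$\theta$. By invariance of $\lambda_X$,
$$\int_X\Phi^2\,d\lambda_X=\E\int_Xf\big(u(t^{2m}(\theta-\theta'))x\big)f(x)\,d\lambda_X(x).$$
The event $v(\theta-\theta')>m$ has probability at most $p^{-\delta'm}$. Outside it, the matrix
$u(t^{2m}(\theta-\theta'))$ has norm at least $p^m$. So (D) gives $\|\Phi\|_2^2\leq Cp^{-\tau'm}$ with
$\tau'=\min(\tau,\delta')$.

Choose $\beta=1-\tau'/12$. Let $S$ be the union of the $G_r$-orbits which are contained in $X_r$ and have
$\nu_n$-measure at most $p^{-3\beta r}$. By (C), each of them has $\nu_n$-measure at most $p^{3(1-\beta)r}$
times its Haar measure. Hence, by the Cauchy--Schwarz inequality,
$$|\E\Phi(Y_n)|\leq\Pb(Y_n\notin S)+p^{3(1-\beta)r/2}\|\Phi\|_2\leq\Pb(Y_n\notin S)+C'p^{-\tau'm/4}.$$
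By Claim~4 and Lemma~\ref{height}, $\Pb(Y_n\notin S)$ is exponentially small in $r$ as soon as $n\geq C''r$. We
conclude by taking for $m$ a small fixed fraction of the total time $n+m$.
\end{proof}

\begin{cor}\label{rank}
There are $C,\kappa>0$, depending only on $p$ and $\delta$, such that for every $\delta$-admissible sequence,
every $h\geq0$ and every $n\geq1$,
$$\big|\Pb(\cork\,H_n(c)=h)-m_p(h)\big|\leq Ce^{-\kappa n}.$$
\end{cor}
\begin{proof}
Apply Theorem~\ref{main} with $r_0=0$ to the indicator function of the lattices of height $h$, and use
Lemma~\ref{dict} and (C).
\end{proof}

\section{A discussion about the assumptions}

An admissible sequence satisfies two conditions: it is built from independent variables, and each of its terms
brings some new randomness. Neither condition can simply be dropped.

\subsection{Independence}

Lemma~\ref{energy} only needs spread digits. But in Proposition~\ref{formula} the direction $\theta$ must be
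independent of the lattice, and Corollary~\ref{rank} fails if we only assume that $\Theta$ is spread.

\begin{ex}
When $\det H_{n-1}(c)\neq0$, exactly one value of $c_{2n-1}$ makes $H_n(c)$ singular. Give this value
conditional probability $3/4$ and share the rest equally among the other values. In all other cases, choose the
next term uniformly. Then $\Theta$ is spread with $\delta=1/4$. The probabilities $q_n=\Pb(\det H_n(c)=0)$
satisfy $q_n\geq\frac34(1-q_{n-1})$, so they cannot converge to $1/p$.
\end{ex}

\subsection{Positive entropy}

As in Theorem~\ref{Sab}, positive entropy alone does not force the Haar measure. The following example is the
analogue of the measures of \cite{Sablik} for which $\sigma^2$ has more invariant sets than $\sigma$.

\begin{ex}
Let $c_i=0$ for odd $i$, and let the other terms be independent and uniform. If $n$ is odd, the $(n+1)/2$ odd
rows of $H_n(c)$ are supported on the $(n-1)/2$ even columns, so $H_n(c)$ is always singular. Here $\Theta$ lies
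in the subfield $\Fp((t^{-2}))$. Sums of copies of $\Theta$ stay in this subfield, so they do not spread out as
they do in the proof of Lemma~\ref{energy}.
\end{ex}

\subsection{What is not proved}

The prime $2$ is not covered. In characteristic $2$ the polynomial $x-2yT-zT^2$ does not determine $y$, and the
proof of Proposition~\ref{formula}(c) breaks down. This has no effect on Theorem~\ref{zero}, which only uses
large primes. We have not followed the dependence of the constants on $p$, so Theorem~\ref{zero} comes without a
rate. Finally, its hypothesis on the atoms is imposed by the reduction modulo $p$, and we do not know how to
remove it.

\section{Extensions to other matrices and other fields}

\subsection{Symmetric Toeplitz matrices over $\Fp$}

\begin{prop}\label{sym}
Let $(\xi_i)_{i\geq0}$ be independent elements of $\Fp$, none of which takes a value with probability larger
than $1-\delta$. Then $\Pb(\det S_n(\xi)=0)\leq2/p+Ce^{-\kappa n}$, where $C,\kappa>0$ depend only on $p$ and
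$\delta$.
\end{prop}
\begin{proof}
Let $\mathcal L$ be the linear form on $\Fp[z,z^{-1}]$ defined by $\mathcal L(z^i)=\xi_{|i|}$. Then $S_n(\xi)$
is the matrix of the bilinear form $(f,g)\mapsto\mathcal L(f(z)g(z^{-1}))$ on the space spanned by the formal
monomials $z^{i-(n+1)/2}$, $1\leq i\leq n$. The involution $z\mapsto z^{-1}$ preserves this form. As $p$ is odd,
the space is the orthogonal sum of the two eigenspaces, and $S_n(\xi)$ is singular iff the form is degenerate on
one of them.

Put $Z=z+z^{-1}$. Each eigenspace has a basis $(\phi Z^i)_{0\leq i<n'}$ with $n'\geq(n-1)/2$. The factor $\phi$
is $1$ or $z-z^{-1}$ when $n$ is odd, and $z^{1/2}\pm z^{-1/2}$ when $n$ is even. In all cases
$\phi(z)\phi(z^{-1})=w(Z)$, where $w$ is one of the polynomials $1$, $4-Z^2$ and $2\pm Z$. In this basis the
matrix of the form is $H_{n'}(c)$, with $c_i=\mathcal L(w(Z)Z^{i-1})$. Let $d=\deg w$. Then $c_i$ is a linear
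combination of $\xi_0,\dots,\xi_{i-1+d}$, in which the last coefficient is $\pm2$, or $1$ if $i-1+d=0$. So,
conditionally on the $\xi_l$ with $l<d$, the sequence $c$ is $\delta$-admissible. We apply Corollary~\ref{rank}
with $h=0$ to both eigenspaces.
\end{proof}

\subsection{Characteristic zero}

\begin{theorem}\label{zero}
Let $(\xi_i)_{i\geq0}$ be independent copies of a non-constant complex random variable whose atoms lie in a
finitely generated subring of $\C$. Then each of the matrices $H_n(\xi)$, $T_n(\xi)$ and $S_n(\xi)$ is
invertible with probability tending to $1$.
\end{theorem}
\begin{proof}
The law of $\xi_0$ is a mixture of an atomic law and a law without atoms. Condition on the set of variables
drawn from the second law and on the values of the other variables. The determinant becomes a polynomial in the
remaining variables. If this polynomial is nonzero, it vanishes with probability $0$. If it is zero, it vanishes
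whatever values we substitute. Replacing the second law by the uniform law on $\{0,1\}$ therefore cannot
decrease the probability that the matrix is singular. So we may assume that $\xi_0$ takes its values in a
finitely generated ring $\mathcal R\subset\C$, and that it has two atoms $x\neq y$, each of mass at least
$\delta>0$.

We now reduce modulo a prime, as in \cite{VWW}. By the Nullstellensatz, the finitely generated ring
$\mathcal R[(x-y)^{-1}]$ has a homomorphism into a number field. The elements of the image are integral outside
finitely many primes, and infinitely many primes split completely in this number field. So for arbitrarily large
$p$ there is a ring homomorphism $\mathcal R[(x-y)^{-1}]\to\Fp$. It separates $x$ from $y$. Hence the image of
$\xi_0$ takes no value with probability larger than $1-\delta$.

A matrix which is singular over $\C$ has a singular image over $\Fp$. By Corollary~\ref{rank} and
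Proposition~\ref{sym}, the upper limit of the probability of singularity is at most $1/p$ for $H_n(\xi)$ and
$T_n(\xi)$, and at most $2/p$ for $S_n(\xi)$. Since $p$ is arbitrarily large, these probabilities tend to $0$.
\end{proof}

\end{document}
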